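\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Ultraproducts and the local lifting property]{Ultraproducts of C*-algebras with the local lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the full $C^*$-algebra of the group $\Z[1/2]^4\rtimes(\Sp_4(\Z)\times\Z)$ does not embed into any norm ultraproduct of $C^*$-algebras with the local lifting property (LLP). This answers the LLP embedding problem of Goldbring and Sinclair in the negative. The hyperfinite II$_1$ factor does not embed either, and the von Neumann algebras that do embed are exactly the finite ones of type I. It follows that a separable $C^*$-algebra need not be an inductive limit of $C^*$-algebras with the LLP.
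\end{abstract}

\section*{Introduction}

Many $C^*$-algebras for which lifting problems have no solution can be approximated by algebras for which they do. This paper is about the limits of such approximation.

Recall that a unital $C^*$-algebra $L$ has the {\it local lifting property} (LLP) if every unital completely positive map from $L$ to a quotient $A/I$ lifts, on each finite-dimensional operator subsystem of $L$, to a unital completely positive map into $A$. A non-unital algebra has the LLP if its unitization does. Nuclear $C^*$-algebras, projective $C^*$-algebras and full $C^*$-algebras of free groups have this property (see \cite{Kirchberg}, \cite{BO}).

The {\it ultraproduct} $\prod_\omega B_n$ of $C^*$-algebras $B_n$ along an ultrafilter $\omega$ is the algebra of bounded families $(b_n)$ modulo those with $\lim_\omega\|b_n\|=0$. When all the $B_n$ coincide it is called an ultrapower. An inductive limit embeds into an ultraproduct of the algebras of its inductive system, so embeddability into an ultraproduct is a very weak form of approximation.

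Kirchberg asked whether every separable $C^*$-algebra embeds into an ultrapower of the Cuntz algebra $\mathcal O_2$ (see \cite{GS1}). Goldbring and Sinclair \cite{GS2} posed a weaker question, the {\it LLP embedding problem}:

\smallskip
Does every separable $C^*$-algebra embed into an ultrapower of a $C^*$-algebra with the LLP?
\smallskip

Failure of the LLP is not in itself an obstruction. The cone over any separable $C^*$-algebra is an inductive limit of projective algebras \cite{LS}. The algebra $C^*(F_2\times F_2)$, for which failure of the LLP was recently obtained in \cite{Ma}, is an inductive limit of algebras with the lifting property \cite{ES}. A related question of Blackadar \cite{Blackadar} asks whether every separable $C^*$-algebra is an inductive limit of semiprojective ones.

We show that the answer to the LLP embedding problem is negative (Theorem \ref{examples}). One counterexample is the full $C^*$-algebra of a finitely presented linear group. Another is a finitely generated subalgebra of the hyperfinite II$_1$ factor $R$. The obstruction applies to a class that contains all exact $C^*$-algebras and all subalgebras of algebras with the LLP. We then determine which von Neumann algebras embed (Corollary \ref{vN}), and show that Blackadar's question has a negative answer if semiprojectivity is replaced by the LLP (Corollary \ref{limits}).

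To our knowledge, negative answers to Kirchberg's question and to the question whether $R$ embeds into an ultraproduct of matrix algebras were announced during 2026. As we recall it, the first, due to OpenAI, uses a dyadic extension of $\Z^3\rtimes \mathrm{SL}_3(\Z)$. We have not been able to consult these texts, and nothing below depends on them. We claim no priority for those two special cases, nor for the idea of transporting a Kazhdan spectral gap along a dilation. Spectral gap was used to compute tensor norms in \cite{Wassermann}, and projective representations of Kazhdan groups were used to disprove the LLP in \cite{ISW}. The argument of \cite{ISW} concerns exact representations, whereas we have to exclude the LLP for every algebra that contains an approximate one.

One step of our proof resembles an argument in Shulman's paper \cite{Shulman}. There a lift is cut down by an approximate unit of the ideal, in such a way that it stays in a prescribed subspace while its norm tends to the norm in the quotient. This is then applied to matrix sequences modulo sequences that tend to zero in a topology weaker than the norm. We apply a similar device to sequences that tend to zero in the trace $2$-norm. It shows that an algebra with the LLP cannot separate two sequences of finite-dimensional representations with the same limit character (Lemma \ref{compare}). On the other hand, we show that every approximate copy of our algebras does separate two such sequences (Lemma \ref{main}).

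\section{Preliminary results and constructions}

We write $\otimes$ for the minimal tensor product. Embeddings are injective $\ast$-homomorphisms and need not be unital. Ultrafilters are taken on arbitrary index sets, and ``almost all $n$'' means all $n$ in some member of the ultrafilter.

For a matrix $y$ we denote by $\tr y$ the normalized trace and put $\|y\|_2=\tr(y^*y)^{1/2}$. The trace norm $\|\cdot\|_1$ and the Hilbert--Schmidt norm $\|\cdot\|_{HS}$ refer to the usual trace $\Tr$. All group representations are unitary.

Let $\mathcal L$ be the class of $C^*$-algebras $B$ with the following property: for every finite-dimensional subspace $E\subseteq B$ there are a unital $C^*$-algebra $L$ with the LLP and an injective linear map $T:E\to L$ such that
$$\|T\|_{cb}\,\|T^{-1}\|_{cb}\le 2,$$
where $T^{-1}$ is defined on $T(E)$. Conditions of this kind go back to \cite{JP}. The class $\mathcal L$ contains all algebras with the LLP and is closed under passing to subalgebras. It also contains all exact $C^*$-algebras, for which $L$ can be taken to be a matrix algebra \cite{Pisier}.

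\medskip

The first lemma rests on a standard formula, also used in the proof of \cite[Corollary 3]{Shulman}. Let $I$ be an ideal in a unital $C^*$-algebra $C$. For a unital $C^*$-algebra $B$ and $x\in B\otimes C$, we denote by $\dot x$ the image of $x$ in $(B\otimes C)/(B\otimes I)$.

\begin{lemma}\label{cut}
Let $\{e_\lambda\}$ be an approximate unit of $I$. Then
\begin{equation}\label{norm}
\|\dot x\|=\lim_\lambda\|x(1\otimes(1-e_\lambda))\|.
\end{equation}
If $E\subseteq B$ is a finite-dimensional subspace, $T$ is a linear map from $E$ to a unital $C^*$-algebra, $x\in E\otimes C$ and $y=(T\otimes\id)x$, then $\|\dot y\|\le\|T\|_{cb}\|\dot x\|$.
\end{lemma}
\begin{proof}
The elements $1\otimes e_\lambda$ form an approximate unit of $B\otimes I$, so (\ref{norm}) is the usual formula for a quotient norm \cite[Theorem 3.1.3]{Murphy}. The lifts $x(1\otimes(1-e_\lambda))$ of $\dot x$ remain in $E\otimes C$, and $T\otimes\id$ maps them to $y(1\otimes(1-e_\lambda))$. Now apply (\ref{norm}) to both $x$ and $y$.
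\end{proof}

\begin{theorem}\label{Kirchberg}{\rm(\cite{Kirchberg}; see also \cite[Chapter 13]{BO})}
If $L$ has the LLP and $C$ is an injective von Neumann algebra, then $L\otimes C=L\otimes_{\max}C$.
\end{theorem}

The maximal tensor product preserves short exact sequences \cite[Proposition 3.7.1]{BO}. Hence, for $L$ and $C$ as in Theorem \ref{Kirchberg} and any closed ideal $I$ of $C$,
\begin{equation}\label{max}
(L\otimes C)/(L\otimes I)=L\otimes_{\max}(C/I).
\end{equation}

\begin{lemma}\label{compare}
Let $B\in\mathcal L$ be unital, let $\Lambda$ be a discrete group, and let $(b_g)_{g\in\Lambda}$ be a finitely supported family in $B$. Let $\sigma_k,\theta_k$, $k\ge1$, be finite-dimensional representations of $\Lambda$ whose normalized characters converge pointwise to the same function. Put
$$x_k=\sum_g b_g\otimes\sigma_k(g),\qquad x_k'=\sum_g b_g\otimes\theta_k(g).$$
Suppose that $\|x_k(1\otimes(1-y))\|\ge r-\|y\|_2$ for all $k$ and all contractions $y$ on the space of $\sigma_k$. Then $r\le 2\sup_k\|x_k'\|$.
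\end{lemma}
\begin{proof}
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Put $C=\prod_k M_{\dim\sigma_k}$ and
$$I=\{(y_k)\in C:\ \lim\nolimits_{\mathcal U}\|y_k\|_2=0\}.$$
Define $C'$ and $I'$ in the same way from the $\theta_k$. We regard $x=(x_k)$ and $x'=(x_k')$ as elements of $B\otimes C$ and $B\otimes C'$.

Let $e_\lambda=(e_{\lambda,k})_k$ be an approximate unit of $I$. For each $\lambda$,
$$\|x(1\otimes(1-e_\lambda))\|\ge\sup_k\,(r-\|e_{\lambda,k}\|_2)=r.$$
Thus $\|\dot x\|\ge r$ by (\ref{norm}). It is enough to show that $\|\dot x\|\le2\|\dot x'\|$.

The quotients $M=C/I$ and $M'=C'/I'$ are von Neumann algebras with faithful normal traces. Our two sequences define representations $\sigma$ and $\theta$ of $\Lambda$ in them, with the same character. So there is an isomorphism $\theta(\Lambda)''\to\sigma(\Lambda)''$ that takes $\theta(g)$ to $\sigma(g)$. Composing it with the trace-preserving conditional expectation of $M'$ onto $\theta(\Lambda)''$, we get a unital completely positive map $\Phi:M'\to M$ with $\Phi(\theta(g))=\sigma(g)$.

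Let $E$ be the span of the $b_g$ and choose $T:E\to L$ as in the definition of $\mathcal L$. Put $z=(T\otimes\id)x$ and $z'=(T\otimes\id)x'$. By (\ref{max}), $\dot z$ and $\dot z'$ are the elements
$$\sum_g Tb_g\otimes\sigma(g)\in L\otimes_{\max}M,\qquad \sum_g Tb_g\otimes\theta(g)\in L\otimes_{\max}M'.$$
The map $\id\otimes\Phi$ is contractive for the maximal norms \cite[Theorem 3.5.3]{BO}, whence $\|\dot z\|\le\|\dot z'\|$. Using Lemma \ref{cut} twice, we obtain
$$\|\dot x\|\le\|T^{-1}\|_{cb}\|\dot z\|\le\|T^{-1}\|_{cb}\|\dot z'\|\le\|T^{-1}\|_{cb}\|T\|_{cb}\|\dot x'\|\le2\|\dot x'\|.\qedhere$$
\end{proof}

We now fix the groups. Let $\beta$ be the standard symplectic form on $\Z^4$ and let
$$\Gamma=\Z^4\rtimes\Sp_4(\Z).$$
Let $\Lambda$ be the set $\Z\times\Z^4\times\Sp_4(\Z)$ with the product
$$(z,v,h)(z',v',h')=(z+z'+\beta(v,hv'),\ v+hv',\ hh').$$
The element $c=(1,0,1)$ is central in $\Lambda$ and $\Lambda/\langle c\rangle=\Gamma$. Every representation of $\Gamma$ will also be regarded as a representation of $\Lambda$. The formula
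$$\alpha(z,v,h)=(4z,2v,h)$$
defines an endomorphism of $\Lambda$ with $\alpha(c)=c^4$. It induces an injective endomorphism of $\Gamma$, which we also denote by $\alpha$. The subgroup $\alpha(\Gamma)$ has index $16$, and $F=\{0,1\}^4\subset\Z^4$ is a set of representatives of its left cosets.

The group $\Gamma$ has property (T), since it is a lattice in $\mathbb R^4\rtimes\Sp_4(\mathbb R)$ \cite[Sections 1.5 and 1.7]{BHV}. In particular its abelianization is finite. As $c^2$ is a commutator, the abelianization of $\Lambda$ is finite too. A central extension of a Kazhdan group that has finite abelianization is again a Kazhdan group \cite[Theorem 1.7.11]{BHV}, so $\Lambda$ has property (T).

Taking a high convolution power of a lazy simple random walk on $\Lambda$, we can therefore fix a finitely supported probability measure $\mu$ on $\Lambda$ with the following property. For every representation $U$ of $\Lambda$, the operator $U(\mu)=\sum_g\mu(g)U(g)$ satisfies
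\begin{equation}\label{gap}
\begin{cases}
\|U(\mu)\|=1&\text{if $U$ has a non-zero invariant vector,}\\
\|U(\mu)\|\le1/8&\text{otherwise.}
\end{cases}
\end{equation}

Two families of finite-dimensional representations will be used.

Let $O_N$ be the set of characters of $\Z^4$ of order exactly $N$. We say that a finite-dimensional representation of $\Gamma$ has {\it level} $N$ if all its weights, that is, the characters of $\Z^4$ occurring in it, belong to $O_N$. An example is the representation on $\ell^2(O_N)$ in which $(v,h)$ sends $\delta_\chi$ to $(h\chi)(v)\delta_{h\chi}$, where $h\chi=\chi\circ h^{-1}$.

For a representation $\sigma$ of $\Gamma$ on $V$, let $\sigma^+$ be the representation of $\Gamma$ induced from the representation $\sigma\circ\alpha^{-1}$ of $\alpha(\Gamma)$. It acts on a space
\begin{equation}\label{ind}
V^+=\bigoplus_{f\in F}\sigma^+(f)V,\qquad\text{and}\qquad\sigma^+(\alpha(g))|_V=\sigma(g).
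\end{equation}

For the second family, let $k\ge1$ and $N=2\cdot4^k$. Define $\theta_k$ on $\ell^2((\Z/N\Z)^4)$ by
$$\theta_k(z,v,h)\delta_a=e^{2\pi i(z+\beta(v,ha))/N}\,\delta_{v+ha}.$$
Since $\Sp_4(\Z)$ preserves $\beta$, this is a representation of $\Lambda$. It satisfies
\begin{equation}\label{minus}
\theta_k(\alpha^k(c))=-1.
\end{equation}

\begin{lemma}\label{characters}
{\rm (i)} If $\sigma$ has level $2^k$, $k\ge1$, then $\sigma^+$ has level $2^{k+1}$.

{\rm (ii)} If $\sigma_k$ has level $2^k$ for each $k$, then the normalized characters of $\sigma_k$ and of $\theta_k$ converge pointwise on $\Lambda$ to the indicator function of $\langle c\rangle$.
\end{lemma}
\begin{proof}
(i) For $v\in\Z^4$, the operator $\sigma^+(2v)$ acts on each summand in (\ref{ind}) as a copy of $\sigma(v)$. So if $\chi$ is a weight of $\sigma^+$, then $\chi^2$ has order $2^k$, and $\chi$ has order $2^{k+1}$.

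(ii) On $\langle c\rangle$ the assertion is clear. Let $g=(z,v,h)$ with $(v,h)\ne(0,1)$.

Put $N=2^k$ and let $T_N$ be the group of characters of $\Z^4$ of order dividing $N$. Then $O_N=T_N\setminus T_{N/2}$ and $|O_N|=\frac{15}{16}|T_N|$. The form $\beta$ identifies $T_N$ equivariantly with $(\Z/N\Z)^4$. An element of order $N$ of this group is the reduction of a primitive integer vector, and every primitive vector is part of a symplectic basis. Hence $\Sp_4(\Z)$ acts transitively on $O_N$, and all $\chi\in O_N$ occur in $\sigma_k$ with the same multiplicity.

If $h=1$, then $\tr\sigma_k(g)$ is the mean of $\chi(v)$ over $O_N$. This is zero as soon as $v\notin\frac N2\Z^4$. If $h\ne1$, choose a non-zero vector $w\in(h-1)\Z^4$. The operator $\sigma_k(g)$ maps the weight space of $\chi$ onto that of $h\chi$, and $h\chi=\chi$ implies $\chi(w)=1$. Therefore
$$|\tr\sigma_k(g)|\le\frac{|\{\chi\in T_N:\chi(w)=1\}|}{|O_N|}=\frac{16}{15}\cdot\frac1{\operatorname{ord}(w\bmod N)}\longrightarrow0.$$

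Finally, put $N=2\cdot4^k$. Then $|\tr\theta_k(g)|$ is at most the proportion of $a\in(\Z/N\Z)^4$ with $v+ha=a$. For $h=1$ and large $k$ there are no such $a$. For $h\ne1$ the proportion is at most the reciprocal of the order of the image of $h-1$ modulo $N$, and this tends to zero.
\end{proof}

For representations $\pi_1,\pi_2$ of $\Gamma$ in a unital $C^*$-algebra $A$, we write $\pi_1\precsim\pi_2$ if there are $w_1,\ldots,w_m\in A$ such that
$$\sum_jw_j^*w_j=1,\qquad w_j\pi_1(g)=\pi_2(g)w_j\quad(g\in\Gamma,\ 1\le j\le m).$$
We call a representation $\pi$ of $\Gamma$ in $A$ {\it self-similar} if

\smallskip
(a) $\pi\circ\alpha\precsim\pi$ and $\pi\precsim\pi\circ\alpha$;

(b) $\|(\pi\otimes\sigma)(\mu)\|=1$ for some representation $\sigma$ of level $2$.
\smallskip

\noindent Condition (b) holds whenever, in some representation of $A$, $\pi$ contains a subrepresentation $\rho$ of level $2$: take $\sigma=\bar\rho$. Both conditions are preserved by unital embeddings of $A$.

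Let
$$G=\Z[1/2]^4\rtimes(\Sp_4(\Z)\times\Z),$$
where the generator $t$ of the last factor acts by multiplication by $2$. This is the ascending HNN extension of $\Gamma$ by $\alpha$. It is finitely presented and is a subgroup of $\mathrm{GL}_5(\Z[1/2])$.

\begin{lemma}\label{selfsimilar}
There are self-similar representations of $\Gamma$ in $C^*(G)$ and in a finitely generated unital $C^*$-subalgebra of $R$.
\end{lemma}
\begin{proof}
Let $\pi$ be the inclusion of $\Gamma$ into $C^*(G)$. Since $tgt^{-1}=\alpha(g)$, condition (a) holds with $m=1$. Every representation of $\Gamma$ is contained in the restriction of the representation of $G$ induced from it, so (b) holds as well.

We turn to $R$, with its trace $\tau$. To each finite word $W$ in two letters $r,i$ we assign a finite-dimensional representation $\rho_W$ of $\Gamma$. For the empty word take any representation of level $2$, and put
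$$\rho_{rW}=\rho_W\circ\alpha,\qquad\rho_{iW}=\rho_W^+.$$
Choose orthogonal projections $p_W\in R$ with $\tau(p_W)=\frac12\,4^{-|W|}$. Their sum is $1$. Realize $\rho_W$ in a unital matrix subalgebra of $p_WRp_W$, and let $\pi=\sum_W\rho_W$. Then (b) holds.

For an irreducible finite-dimensional representation $\sigma$, let $s(\sigma)$ and $s'(\sigma)$ be the traces of the $\sigma$-isotypic projections of $\pi$ and of $\pi\circ\alpha$. Let $q(\sigma,\rho)$ be the fraction of the dimension of $\rho$ occupied by its $\sigma$-isotypic part. Then
$$s(\sigma)=\sum_W\tau(p_W)\,q(\sigma,\rho_W),\qquad s'(\sigma)=\sum_W\tau(p_W)\,q(\sigma,\rho_W\circ\alpha).$$
Since $\tau(p_W)=4\tau(p_{rW})$, we have $s'\le4s$. By (\ref{ind}), $\rho_{iW}\circ\alpha$ contains $\rho_W$ and has $16$ times its dimension. Keeping only the words that begin with $i$ in the formula for $s'$, we get $s\le64s'$.

Let $(\pi_1,\pi_2)$ be either $(\pi\circ\alpha,\pi)$ or $(\pi,\pi\circ\alpha)$, and fix $\sigma$ occurring in $\pi_1$. The $\sigma$-isotypic part of $\pi_l$ has the form $\sum_{a,b}\sigma(g)_{ab}f^{(l)}_{ab}$ for a system of matrix units $f^{(l)}_{ab}$ in $R$. We have just seen that $\tau(f^{(1)}_{11})\le64\,\tau(f^{(2)}_{11})$. So there are partial isometries $v_1,\ldots,v_{64}\in R$ with $\sum_jv_j^*v_j=f^{(1)}_{11}$ and $v_jv_j^*\le f^{(2)}_{11}$. The partial isometries
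$$w_{j,\sigma}=\sum_af^{(2)}_{a1}v_jf^{(1)}_{1a}$$
intertwine $\pi_1$ with $\pi_2$, and $\sum_jw_{j,\sigma}^*w_{j,\sigma}$ is the $\sigma$-isotypic projection of $\pi_1$. For distinct $\sigma$ their initial projections are orthogonal, and so are their final projections. Hence the strongly convergent sums $w_j=\sum_\sigma w_{j,\sigma}$ show that $\pi_1\precsim\pi_2$.

Since $\Gamma$ is finitely generated, $\pi(\Gamma)$ and the two families of intertwiners generate a finitely generated $C^*$-algebra.
\end{proof}

\section{Main results}

Let $\pi$ be a self-similar representation of $\Gamma$ in an ultraproduct $\prod_\omega B_n$ of unital $C^*$-algebras. For each $g\in\Gamma$ lift $\pi(g)$ to a family of unitaries $u_n(g)\in B_n$, and regard $u_n$ also as a function on $\Lambda$. For a finite-dimensional representation $\sigma$ of $\Lambda$ put
$$x_n(\sigma)=\sum_{g\in\Lambda}\mu(g)\,u_n(g)\otimes\sigma(g),\qquad\Sigma_n=\{\sigma:\ \|x_n(\sigma)\|>1/4\}.$$

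The statements of the next lemma hold for all $\sigma$ at once. They can therefore be iterated indefinitely for a fixed $n$, although $u_n$ is only approximately multiplicative.

\begin{lemma}\label{main}
For almost all $n$ the following hold.
\begin{itemize}
\item[(i)] $\Sigma_n$ contains a representation of $\Gamma$ of level $2$.
\item[(ii)] If $\sigma\in\Sigma_n$, then $\sigma\circ\alpha\in\Sigma_n$.
\item[(iii)] If $\sigma\in\Sigma_n$ is a representation of $\Gamma$, then $\sigma^+\in\Sigma_n$.
\item[(iv)] If $\sigma\in\Sigma_n$, then $\sigma(c)\ne-1$.
\item[(v)] If $\sigma\in\Sigma_n$ is irreducible and $y$ is a contraction on its space, then
$$\|x_n(\sigma)(1\otimes(1-y))\|\ge\tfrac34-\|y\|_2.$$
\end{itemize}
\end{lemma}
\begin{proof}
For the representation $\sigma$ in condition (b) we have $\lim_\omega\|x_n(\sigma)\|=1$. This gives (i).

Represent each $B_n$ faithfully and unitally on a Hilbert space $H_n$. Given finite-dimensional representations $\sigma_n$ of $\Lambda$ on spaces $V_n$, let $\mathcal H$ be the ultraproduct of the Hilbert spaces $H_n\otimes V_n$. The algebra $\prod_\omega B_n$ acts on $\mathcal H$ and commutes with the representation $\sigma_\omega=(1\otimes\sigma_n)_n$. Thus
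$$U(g)=\pi(g)\sigma_\omega(g)$$
is a representation of $\Lambda$, and $\|U(\mu)\|=\lim_\omega\|x_n(\sigma_n)\|$. By (\ref{gap}),
\begin{equation}\label{criterion}
\sigma_n\in\Sigma_n\text{ for almost all }n\iff U\text{ has a non-zero invariant vector.}
\end{equation}

Suppose that one of (ii)--(v) fails for almost all $n$. For these $n$ choose a counterexample $\sigma_n\in\Sigma_n$, and for the other $n$ let $\sigma_n$ be trivial. By (\ref{criterion}) there is a $U$-invariant unit vector $\xi\in\mathcal H$. We represent it by unit vectors $\xi_n\in H_n\otimes V_n$ and obtain a contradiction in each case.

(ii) Let $w_j$ be the intertwiners for $\pi\circ\alpha\precsim\pi$, and choose $j$ with $w_j\xi\ne0$. Then
$$\pi(g)\sigma_\omega(\alpha(g))w_j\xi=w_jU(\alpha(g))\xi=w_j\xi.$$
By (\ref{criterion}), $\sigma_n\circ\alpha\in\Sigma_n$ for almost all $n$.

(iii) Let $w_j'$ be the intertwiners for $\pi\precsim\pi\circ\alpha$, and choose $j$ with $\eta=w_j'\xi\ne0$. Let $U^+$ be the representation of $\Gamma$ constructed from the $\sigma_n^+$. Its space contains $\mathcal H$, and by (\ref{ind})
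$$U^+(\alpha(g))\eta=\pi(\alpha(g))\sigma_\omega(g)w_j'\xi=w_j'U(g)\xi=\eta.$$
So the vector $\sum_{f\in F}U^+(f)\eta$ is $U^+$-invariant. Its summands lie in the ultraproducts of the mutually orthogonal spaces $H_n\otimes\sigma_n^+(f)V_n$, so it is not zero. By (\ref{criterion}), $\sigma_n^+\in\Sigma_n$ for almost all $n$.

(iv) Here $\pi(c)=1$ and $\sigma_\omega(c)=-1$. Hence $U(c)=-1$, which is impossible since $\xi$ is invariant.

(v) Let $d_n=\dim V_n$. Define a density matrix $D_n$ on $V_n$ by
$$\Tr(D_na)=\langle(1\otimes a)\xi_n,\xi_n\rangle.$$
The vector $(u_n(g)\otimes\sigma_n(g))\xi_n$ gives in the same way the density matrix $\sigma_n(g)D_n\sigma_n(g)^*$. Put $h_n=D_n^{1/2}$. By the Powers--St{\o}rmer inequality \cite[Proposition 6.2.4]{BO},
\begin{align*}
\|\sigma_n(g)h_n\sigma_n(g)^*-h_n\|_{HS}^2&\le\|\sigma_n(g)D_n\sigma_n(g)^*-D_n\|_1\\
&\le2\|(u_n(g)\otimes\sigma_n(g))\xi_n-\xi_n\|,
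\end{align*}
and the right-hand side tends to zero along $\omega$ for every $g$.

Write $h_n=s_nd_n^{-1/2}1+h_n^0$, where $s_n\ge0$ and $\Tr h_n^0=0$. Since $\sigma_n$ is irreducible, conjugation by $\sigma_n$ has no non-zero invariant vectors of trace zero. By (\ref{gap}),
$$\tfrac78\|h_n^0\|_{HS}\le\sum_g\mu(g)\|\sigma_n(g)h_n\sigma_n(g)^*-h_n\|_{HS}\longrightarrow0.$$
As $\|h_n\|_{HS}=1$, it follows that $s_n\to1$. Consequently
$$\epsilon_n:=\|D_n-d_n^{-1}1\|_1\le2\|h_n-d_n^{-1/2}1\|_{HS}\longrightarrow0.$$
For any contraction $y$ on $V_n$ we have $\|(1\otimes y)\xi_n\|^2\le\|y\|_2^2+\epsilon_n$. Since $\|x_n(\sigma_n)\|\le1$,
$$\|x_n(\sigma_n)(1\otimes(1-y))\xi_n\|\ge\|x_n(\sigma_n)\xi_n\|-\epsilon_n^{1/2}-\|y\|_2.$$
But $\lim_\omega\|x_n(\sigma_n)\xi_n\|=\|U(\mu)\xi\|=1$. So $\sigma_n$ satisfies (v) for almost all $n$.
\end{proof}

\begin{theorem}\label{general}
Let $A$ be a unital $C^*$-algebra in which $\Gamma$ has a self-similar representation. If $A$ embeds into $\prod_\omega B_n$, then $B_n\notin\mathcal L$ for almost all $n$.
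\end{theorem}
\begin{proof}
Lift the image of the unit of $A$ to a family of projections $p_n\in B_n$. Since $\mathcal L$ is closed under passing to subalgebras, we may replace $B_n$ by $p_nB_np_n$. So we assume that the algebras and the embedding are unital. Fix $n$ for which all the conclusions of Lemma \ref{main} hold.

If a direct sum of representations belongs to $\Sigma_n$, then so does one of its summands. By (i), (iii) and Lemma \ref{characters}(i), we can therefore choose inductively irreducible representations $\sigma_k\in\Sigma_n$ of level $2^k$, $k\ge1$.

On the other hand, no $\theta_k$ belongs to $\Sigma_n$. Otherwise $k$ applications of (ii) would give $\theta_k\circ\alpha^k\in\Sigma_n$, and this contradicts (iv) by (\ref{minus}). Thus
$$\sup_k\|x_n(\theta_k)\|\le1/4.$$

Suppose that $B_n\in\mathcal L$. By Lemma \ref{characters}(ii), the sequences $\sigma_k$ and $\theta_k$ have the same limit character. By (v), Lemma \ref{compare} applies with $b_g=\mu(g)u_n(g)$ and $r=3/4$. It gives $3/4\le1/2$, a contradiction.
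\end{proof}

Together with Lemma \ref{selfsimilar}, this solves the LLP embedding problem.

\begin{theorem}\label{examples}
The algebra $C^*\big(\Z[1/2]^4\rtimes(\Sp_4(\Z)\times\Z)\big)$ does not embed into any ultraproduct of $C^*$-algebras from $\mathcal L$. In particular it does not embed into any ultraproduct of $C^*$-algebras with the LLP, or of exact $C^*$-algebras. The same is true of a finitely generated $C^*$-subalgebra of the hyperfinite {\rm II}$_1$ factor.
\end{theorem}

\begin{cor}\label{vN}
For a von Neumann algebra $M$ the following are equivalent:
\begin{itemize}
\item[(i)] $M$ embeds into an ultraproduct of nuclear $C^*$-algebras;
\item[(ii)] $M$ embeds into an ultraproduct of $C^*$-algebras with the LLP;
\item[(iii)] $M$ embeds into an ultraproduct of $C^*$-algebras from $\mathcal L$;
\item[(iv)] $M$ is finite and of type {\rm I}.
\end{itemize}
\end{cor}
\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear.

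If (iv) fails, then $M$ has a non-zero direct summand that is either of type II$_1$ or properly infinite. In the first case this summand contains $R$. In the second it contains $B(\ell^2)$, and hence again $R$. So (iii) fails by Theorem \ref{examples}.

If (iv) holds, then $M=\prod_{k\ge1}M_k(Z_k)$ with commutative, possibly zero, algebras $Z_k$. The coordinate projections embed $M$ into the ultraproduct of the nuclear algebras $\bigoplus_{k\le n}M_k(Z_k)$ along any free ultrafilter on $\mathbb N$.
\end{proof}

\begin{cor}\label{limits}
A $C^*$-algebra that contains one of the two separable algebras of Theorem \ref{examples} is not an inductive limit of $C^*$-algebras with the LLP, or more generally of algebras from $\mathcal L$. The connecting maps are not assumed to be injective or surjective.
\end{cor}
\begin{proof}
Let $A=\varinjlim(B_n,\phi_{n,m})$, and let $\omega$ be an ultrafilter containing all tails of the directed index set. For $b\in B_m$, the norm of the image of $b$ in $A$ is $\lim_n\|\phi_{n,m}(b)\|$. So the maps $b\mapsto(\phi_{n,m}(b))_{n\ge m}$ define an embedding of $A$ into $\prod_\omega B_n$, and Theorem \ref{examples} applies.
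\end{proof}

Recall that a unital $C^*$-algebra $B$ is existentially closed if, for every unital inclusion $B\subseteq C$, the diagonal embedding of $B$ into some ultrapower of $B$ extends to an embedding of $C$ (see \cite{GS1}). Taking $C=B\otimes C^*(G)$, we obtain the following.

\begin{cor}
No existentially closed $C^*$-algebra has the LLP or embeds into a $C^*$-algebra with the LLP.
\end{cor}

\begin{remark}\rm
We do not settle Blackadar's question, because we do not know whether semiprojective $C^*$-algebras belong to $\mathcal L$. By Corollary \ref{limits}, either $C^*(G)$ is not an inductive limit of semiprojective $C^*$-algebras, or there is a semiprojective $C^*$-algebra that is not exact and does not embed into any $C^*$-algebra with the LLP.
\end{remark}

\end{document}
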